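# The square-root law for almost commuting matrices: the sphere, the torus, and four real symmetric matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hastings and Loring proved that a $\delta$-representation of the sphere with zero Bott index is within $\delta^{1/12-o(1)}$ of an exact representation. We prove the optimal bound $C\delta^{1/2}$ for both the sphere and the torus, in the real, complex and self-dual classes. For nonzero index we obtain a normal form with the same error. The method applies to all polyhedra of dimension at most two, and to dimension at most four for real matrices. In particular, Lin's theorem holds, with the optimal exponent, for three and for four real symmetric matrices.

## 1. Introduction

Norms are operator norms, and $\mathbb F$ is $\mathbb R$, $\mathbb C$ or $\mathbb H$. A *tuple* $H=(H_1,\dots,H_d)$ consists of self-adjoint matrices over $\mathbb F$, that is, real symmetric, Hermitian, or self-dual Hermitian matrices. We write $H\approx_\varepsilon H'$ if $\max_j\|H_j-uH'_ju^*\|\le\varepsilon$ for some unitary $u$ over $\mathbb F$.

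An *exact representation* of $X\subset\mathbb R^d$ is a commuting tuple with joint spectrum in $X$. A *$\delta$-representation of $S^{d-1}$* is a tuple with $\|[H_i,H_j]\|\le\delta$ and $\|\sum H_j^2-1\|\le\delta$.

### Previous results

* **Pairs.** Lin [Lin] proved that two almost commuting Hermitian matrices are near commuting ones. Kachkovskiy and Safarov [KS] obtained the optimal bound $C\delta^{1/2}$. The real and self-dual versions of Lin's theorem are in [LS2].
* **The sphere.** Loring [Lo] showed that the Bott index is the only obstruction. The main theorem of Hastings and Loring [HL] gives the rate $\delta^{1/12-o(1)}$. Their argument combined with [KS] gives $\delta^{1/4}$ [He, Theorem 2.3], the best rate I know of. Loring and Sørensen [LS1] settled the real and self-dual cases without a rate.
* **The torus.** For two unitaries the winding number is the only obstruction [ELP, GL]. Dor-On, Hall and Kachkovskiy [DHK] obtained the rate $\delta^{2/15}$. Herrera [He] obtained $\delta^{1/8}$ while preserving various symmetries. Qualitative results for general two-dimensional spaces are in [ELP, GL, ES].
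* **Several real matrices.** Lin's theorem fails for five real symmetric matrices [BLR]. The case of three is stated as open in [CL].

### New results

For the sphere, let $G_n^\pm$ be the two triples $\pm 2(n^2-1)^{-1/2}(S^1,S^2,S^3)$, where the $S^j$ are the $n\times n$ spin matrices. For the torus, let $G_n^\pm$ be the $n\times n$ clock and shift pair in its two orders. In both cases label them so that $G_n^\pm$ has index $\pm1$ (see [HL, §§3–4]). Over $\mathbb H$, both symbols denote $G_n^+\oplus\overline{G_n^+}$. A pair of unitaries is identified with the tuple of their four real and imaginary parts. Thus $\mathbb F=\mathbb R$ means symmetric unitaries and $\mathbb F=\mathbb H$ means self-dual unitaries.

**Theorem 1.** *There are absolute constants $C,c,\delta_0>0$ with the following property. Let $0<\delta\le\delta_0$. Let $H$ be a $\delta$-representation of $X=S^2$ over $\mathbb F$, or a pair of unitaries over $\mathbb F$ with $\|[U_1,U_2]\|\le\delta$, in which case $X=\mathbb T^2$. Let $\nu$ be its index: the Bott index over $\mathbb C$, the Pfaffian–Bott index in $\{0,1\}$ over $\mathbb H$, and $0$ over $\mathbb R$. Then there is an exact representation $Z$ of $X$ over $\mathbb F$ such that*
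$$H\approx_{C\sqrt\delta}\big(G_n^{\operatorname{sign}\nu}\big)^{\oplus|\nu|}\oplus Z,\qquad n=\lfloor c/\delta\rfloor .$$
*In particular, if $\nu=0$, then $H$ is within $C\sqrt\delta$ of an exact representation. The exponent $1/2$ is optimal.*

For real matrices the sphere relation can be dropped.

**Theorem 2.** *Let $H_1,\dots,H_d$ be real symmetric matrices, with $d\le4$. There are commuting real symmetric matrices $H_j'$ with*
$$\max_j\|H_j-H_j'\|\le C\max_{i,j}\|[H_i,H_j]\|^{1/2},$$
*where $C$ is absolute. Both the exponent and the bound $d\le4$ are optimal.*

Both theorems rest on a general one. Put
$$\kappa=4\ \text{ for }\mathbb F=\mathbb R,\qquad \kappa=2\ \text{ for }\mathbb F=\mathbb C,\mathbb H .$$
A *cubical complex* is a finite union of closed cells of the unit grid in some $\mathbb R^D$. Call $X\subset\mathbb R^d$ *admissible* if there is a bi-Lipschitz homeomorphism $\varphi:X\to K$ onto a cubical complex of dimension at most $\kappa$. This includes all finite polyhedra and all compact smooth submanifolds of such dimension.

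Call $H$ a *$\delta$-model* of $X$ if $\|[H_i,H_j]\|\le\delta$ and
$$\operatorname{dist}(y,X)\le\Big(\sum_j\|(H_j-y_j)\xi\|^2\Big)^{1/2}+\sqrt\delta\qquad(y\in\mathbb R^d,\ \|\xi\|=1).\tag{1}$$
By the triangle inequality, $\delta$-representations of spheres with $\delta\le1$ are $\delta$-models. So are the unitary pairs of Theorem 1. Each $\kappa$-cell $\tau$ of $K$ gives an index $\operatorname{ind}_\tau H$, defined in §3.

**Theorem 3.** *For admissible $X$ there are $C,c,\delta_0>0$ such that the following holds for every $\delta$-model $H$ of $X$ with $0<\delta\le\delta_0$. If all $\operatorname{ind}_\tau H$ vanish, then $H$ is within $C\sqrt\delta$ of an exact representation of $X$ over $\mathbb F$. Otherwise its distance from every such representation is at least $c$.*

In §8 we deduce answers to the two questions on Wannier functions left open in [HL, §5.2]. No constant depends on the size of the matrices. The constants are not explicit.

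### Method and credit

We first round $H$ cell by cell on a grid of mesh about $\sqrt\delta$, allowing an extra commuting summand whose rank is controlled locally. We then show that $H$ already contains such a summand. The key step is a pigeonhole argument that moves almost all of the rank to grid vertices, where no extra summand is needed.

Several ingredients have precedents. Dilation by partitions of unity comes from [D, Ha, KS]. Removing spectrum cell by cell comes from [FR, KS]. Trading a homotopy for a commuting summand, and then absorbing that summand, is familiar from [Da, GL]. Herrera [He] also applies the sphere theorem locally on the torus. The two main external inputs are qualitative and are stated in §4.

## 2. Modules and dilations

Hilbert spaces are finite-dimensional, and dimensions are taken over $\mathbb F$. A real or quaternionic operator can be viewed as a complex operator commuting with an antiunitary $\Theta$, where $\Theta^2=\pm1$. We use this freely in estimates. All constructions preserve $\mathbb F$-linearity. The letters $C,c$ denote positive constants depending only on $X$, $\varphi$ and the ambient dimensions.

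An exact representation of $X$ is the same as an orthogonal decomposition $\mathcal K=\bigoplus_{x\in X}\mathcal K_x$, so we also call it an *$X$-module*. Real functions on $X$ act on it by multiplication, and its tuple consists of the coordinates $x_j$. Put $\mathcal K(\Gamma)=\bigoplus_{x\in\Gamma}\mathcal K_x$, and let $\Gamma^{+r}$ be the closed $r$-neighbourhood of $\Gamma$. A map $g$ gives a module $g_*\mathcal K$ by moving $\mathcal K_x$ to $g(x)$.

For an operator $B$ between spaces carrying tuples $H$ and $H'$, put
$$\partial B=\max_j\|H_j'B-BH_j\|.$$
Then $\partial B^*=\partial B$ and $\partial(BB')\le\|B\|\,\partial B'+\|B'\|\,\partial B$.

An operator $T$ between modules has *propagation at most $r$* if its $(x,y)$ block vanishes for $|x-y|>r$. The matrix coefficients of $e^{itx_j}Te^{-itx_j}$ then have frequencies in $[-r,r]$. Bernstein's inequality bounds their $l$-th derivatives by $r^l\|T\|$. Hence
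$$\partial T\le r\|T\|,\qquad \|e^{ux_j}Te^{-ux_j}-T\|\le(e^{|u|r}-1)\|T\|\quad(u\in\mathbb R).\tag{2}$$

An *$\varepsilon$-dilation* of $H$ is an isometry $V$ into an $X$-module with $\partial V\le\varepsilon$. Its range projection $P=VV^*$ satisfies $\partial P\le2\varepsilon$. A direct sum of $\varepsilon$-dilations is an $\varepsilon$-dilation.

**Lemma 1.**

(a) *If $\|B\|\le2$ and $B^*B\ge\beta>0$, then the isometry $W=B(B^*B)^{-1/2}$ satisfies $\partial W\le C_\beta\,\partial B$.*

(b) *Let $W$ be an isometry from the space of a tuple $Z$ to the space of $H$, with $\partial W\le\varepsilon$. Let $W'$ be the inclusion of $(\operatorname{ran}W)^\perp$, and put $H'=W'^*HW'$. Then $\partial W'\le\varepsilon$ and $H\approx_{2\varepsilon}Z\oplus H'$.*

*Proof.* (a) Expand $(B^*B)^{-1/2}$ in powers of $1-B^*B/4$, whose norm is at most $1-\beta/4$. Apply the product rule to each term.

(b) We have $\|H_jW'-W'H_j'\|=\|W^*H_jW'\|=\|W'^*(H_jW-WZ_j)\|\le\varepsilon$. Now use the unitary $(W,W')$. ∎

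Fix a real $\rho\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\rho(t-m)^2=1$.

**Lemma 2.** *Let $H$ be a tuple on $\mathcal H$ with commutators of norm at most $\delta$, and let $a>0$. Define $R:\mathcal H\to\bigoplus_{m\in a\mathbb Z^d}\mathcal H$ by*
$$(R\xi)_m=\rho\Big(\frac{H_d-m_d}a\Big)\cdots\rho\Big(\frac{H_1-m_1}a\Big)\xi .$$
*Then $R$ is an isometry with finitely many nonzero components. For every operator $B$ on $\mathcal H$,*
$$\|(1\otimes B)R-RB\|\le C\,\partial B/a,\qquad \|m_jR-RH_j\|\le a+C\delta/a .$$

*Proof.* First let $d=1$ and, by scaling, $a=1$. The isometry property and the second estimate follow from the spectral theorem. For the first estimate, Poisson summation gives
$$u_\theta(t):=\sum_m e^{2\pi im\theta}\rho(t-m)=\sum_{l\in\mathbb Z}\hat\rho(\theta+l)e^{2\pi i(\theta+l)t}.$$
Since $\|[e^{isH},B]\|\le|s|\,\partial B$, we have $\|[u_\theta(H),B]\|\le C\,\partial B$ uniformly in $\theta$. By Parseval's identity,
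$$\sum_m\|[\rho(H-m),B]\xi\|^2=\int_0^1\|[u_\theta(H),B]\xi\|^2\,d\theta\le C(\partial B)^2\|\xi\|^2 .$$

In general $R$ is a composition of $d$ such isometries, and we move $B$ through them one at a time. The operator $m_j$ commutes with the factors after the $j$-th. It becomes $H_j$ at the $j$-th factor at cost $a$. It then passes the remaining factors at cost $C\delta/a$. ∎

**Lemma 3.** *Let $X$ be compact and $\delta>0$. A $\delta$-model of $X$ on $\mathcal H$ has a $C\sqrt\delta$-dilation into a module of dimension at most $C_\delta\dim\mathcal H$.*

*Proof.* Take $a=\sqrt\delta$ in Lemma 2. Then $\|(1\otimes H_j-m_j)R\|\le Ca$. By (1), for unit $\xi$,
$$\sum_m(\operatorname{dist}(m,X)-a)_+^2\,\|(R\xi)_m\|^2\le C_1a^2 .$$
Keep only the components with $\operatorname{dist}(m,X)\le(1+\sqrt{2C_1})a$, and move each such $m$ to a nearest point of $X$. The resulting operator $B$ satisfies $B^*B\ge\frac12$ and $\partial B\le Ca$. Apply Lemma 1(a). ∎

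For an operator $P$ on a module, define
$$\lambda_a(P)=\sup\{\|[f,P]\|:\ f\text{ real},\ |f|\le1,\ \operatorname{Lip}f\le1/a\}.$$
Such functions extend from any subset to the whole Euclidean space with the same bounds, so their domain is immaterial. For $\Lambda\ge1$ we have $\lambda_{a/\Lambda}\le\Lambda\lambda_a$.

**Lemma 4.** *Let $P$ be a projection on a module.*

(a) $\lambda_a(P)\le C(\partial P/a)^{1/2}$.

(b) *Let $\chi_i$ be the indicators of sets at mutual distance at least $a$, and let $\chi=\sum\chi_i$. Then $\|\chi P\chi-\sum\chi_iP\chi_i\|\le2\lambda_a(P)$.*

(c) *If $f$ is a $(1/a)$-Lipschitz map into $S^k$, then $PfP$ is a $C\lambda_a(P)^2$-representation of $S^k$ on $\operatorname{ran}P$.*

*Proof.* (a) Apply Lemma 2 to the coordinate tuple, with mesh $b$. For $f$ as in the definition of $\lambda_a$, the function $R^*f(m)R$ is within $\sqrt d\,b/a$ of $f$. Since $f(m)$ commutes with $1\otimes P$, we get $\|[f,P]\|\le Cb/a+C\,\partial P/b$. Optimize over $b$.

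(b) Let $f$ take independent random signs on the sets. Then $\|\chi(P-fPf)\chi\|\le\|[f,P]\|\le2\lambda_a(P)$. Take expectations.

(c) Use $Pf_if_jP-Pf_iPf_jP=Pf_i(1-P)f_jP$. ∎

## 3. The index

For a $(\kappa+1)$-tuple $A$, put
$$S(A)=\begin{pmatrix}A_{\kappa+1}&z^*\\ z&-A_{\kappa+1}\end{pmatrix},\qquad z=\begin{cases}A_1+iA_2,&\kappa=2,\\ A_1+\mathbf iA_2+\mathbf jA_3+\mathbf kA_4,&\kappa=4.\end{cases}$$
If $A$ is a $\delta$-representation of $S^\kappa$, then $\|S(A)^2-1\|\le C\delta$. Whenever $S(A)$ is invertible, define $\operatorname{ind}A$ as follows.

* Over $\mathbb C$, it is half the signature of $S(A)$. This is the Bott index.
* Over $\mathbb R$, it is half the signature of the quaternionic Hermitian matrix $S(A)$.
* Over $\mathbb H$, let $\Theta_0$ be an antiunitary on $\mathbb C^2$ anticommuting with the Pauli matrices. Then $iS(A)$ is real and skew-symmetric for the real structure $\Theta_0\otimes\Theta$. The index lies in $\mathbb Z/2$, and it is $0$ exactly when the Pfaffian has the same sign as for $A=(0,0,1)$. This is the index of [HL, §6.2], written additively.

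The index is locally constant, unitarily invariant, additive under direct sums, and zero on commuting tuples.

For a complex triple $A$, the quaternionic triple $A\oplus\bar A$ has index $\operatorname{ind}A$ modulo $2$. Indeed, its Pfaffian is $\det S(A)$ up to a sign depending only on the size.

**Lemma 5.** *If $\kappa=2$ and $\operatorname{ind}A=\nu$, then $A_3$ has at least $|\nu|$ nonnegative eigenvalues.*

*Proof.* Let $\mathcal N$ be the negative spectral subspace of $A_3$. Then $S(A)$ is negative definite on $\mathcal N\oplus0$ and positive definite on $0\oplus\mathcal N$. Over $\mathbb C$ this gives $|\nu|\le\operatorname{codim}\mathcal N$. Over $\mathbb H$, suppose that $\mathcal N$ is the whole space. Then $S(uA_1,uA_2,A_3)$ is invertible for $0\le u\le1$, so $\nu=0$. ∎

Let $V$ be an $\varepsilon$-dilation of $H$, and let $f:X\to S^\kappa$ be continuous. Put $\operatorname{ind}(H,f)=\operatorname{ind}(V^*fV)$. We use two facts.

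**(I1)** Fix a compact family of maps $f$. For small enough $\varepsilon$, these indices are defined and independent of $V$. They are constant along paths in the family, additive, and zero for exact representations. They agree for tuples $H\approx_\varepsilon H'$ that both have $\varepsilon$-dilations.

To see this, note that $\|p(x)V-Vp(H)\|\le C_p\varepsilon$ for each polynomial $p$ with a fixed ordering of its factors. Then approximate the family uniformly by finitely many polynomials.

**(I2)** If $f^u$ is a homotopy of $\Lambda$-Lipschitz maps and $\Lambda\varepsilon\le c$, then $\operatorname{ind}(V^*f^uV)$ is defined and constant. This follows from Lemma 4(a) and (c).

**Collapse maps.** Suppose a function on a cubical complex is bounded by $1$ and is $\Lambda$-Lipschitz on each cell, where $\Lambda\ge1$. Then it is $2\Lambda$-Lipschitz. Indeed, two points at distance less than $1$ lie in cells sharing a point whose coordinates lie between theirs.

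Let $\dim K\le k$, and identify the plane of each $k$-cell isometrically with $\mathbb R^k$. Cells of a subdivision inherit this identification. Let $\Omega$ be a closed ball in the interior of a $k$-cell, with centre $b$ and radius $a$. Define
$$F_\Omega(x)=\Big(\sin(\pi t)\frac{x-b}{|x-b|},\ \cos\pi t\Big),\qquad t=\frac{|x-b|}a,\quad x\in\Omega .$$
Outside $\Omega$, put $t=1$ and let $F_\Omega$ equal the south pole $\mathsf s$. Then $F_\Omega:K\to S^k$ is $(C/a)$-Lipschitz. Two balls in the same cell give homotopic maps, by linear interpolation of centres and radii.

Let $\Omega_\sigma$ be the ball of radius $\frac14$ about the centre of the $k$-cell $\sigma$, and put $F_\sigma=F_{\Omega_\sigma}$. These balls are at mutual distance at least $\frac14$. For a $\kappa$-cell $\tau$, define
$$\operatorname{ind}_\tau H=\operatorname{ind}(H,F_\tau\circ\varphi).$$

## 4. Stable rounding on spheres

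We use the following published results.

**(A)** ([Lo] or [HL] over $\mathbb C$; [LS1] over $\mathbb R$ and $\mathbb H$.) *For every $\gamma>0$ there is $\delta>0$ such that each $\delta$-representation of $S^2$ over $\mathbb F$, of index zero if $\mathbb F\ne\mathbb R$, is within $\gamma$ of an exact representation over $\mathbb F$.*

**(B)** *Let $k\ge1$, let $\mathcal B$ be a separable real $C^*$-algebra, and let $\mathbb K$ be the real compact operators. There is a bijection, natural in $\mathcal B$,*
$$[[C_0(\mathbb R^k,\mathbb R),\,\mathcal B\otimes\mathbb K]]\cong KO_{-k}(\mathcal B),$$
*where the left side is the set of homotopy classes of asymptotic morphisms.*

Statement (B) combines two theorems. The algebra $C_0(\mathbb R^k,\mathbb R)$ is a suspension, hence homotopy symmetric. So the left side is its $E$-theory group, by the real version [BL, §4] of the unsuspension theorem of Dadarlat and Loring [DL]. Real $E$-theory agrees with $KK$-theory when the first argument is nuclear [BLR].

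**Proposition 6.** *Let $1\le k\le\kappa$ and $\gamma>0$. There are $\delta_\gamma>0$ and $M_\gamma$ with the following property. Let $A$ be a $\delta_\gamma$-representation of $S^k$ on $\mathbb F^n$, of index zero if $k=\kappa$. Then $A\oplus Z\approx_\gamma Z'$ for exact representations $Z,Z'$ of $S^k$ with $\dim Z\le M_\gamma n$.*

*Proof.* For $k=1$, take the real and imaginary parts of the polar part of $z=A_1+iA_2$. The relation $\Theta z\Theta^{-1}=z^*$ passes to the polar part, so this preserves $\mathbb F$. For $k=2$, use (A).

It remains to treat $\mathbb F=\mathbb R$ and $k=3,4$. Suppose the assertion fails for some $\gamma$. Choose counterexamples $A^{(i)}$, of size $n_i$, to the values $\delta_\gamma=1/i$ and $M_\gamma=i$. They define a unital homomorphism from $C(S^k,\mathbb R)$ to
$$\mathcal M=\prod_i M_{n_i}(\mathbb R)\Big/\bigoplus_i M_{n_i}(\mathbb R).$$
Let $\alpha$ be its restriction to $I=C_0(S^k\setminus\{\mathsf s\},\mathbb R)$. We claim that $\alpha_*$ vanishes on $KO_{-k}(I)\cong\mathbb Z$.

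For $k=3$, we have $KO_{-3}(\mathcal M)=KO_1(\mathcal M\otimes\mathbb H)=0$. Indeed, a unitary matrix over $\mathcal M\otimes\mathbb H$ lifts to a sequence of quaternionic unitaries. Each of these is the exponential of a skew-adjoint matrix of norm at most $\pi$.

For $k=4$, the group $KO_{-4}(I)=KO_0(I\otimes\mathbb H)$ is generated by $[p]-[p(\mathsf s)]$. Here $p(x)=\frac12(1+S(x))$ is the quaternionic Hopf line bundle on $S^4$. The image of $p$ lifts to the positive spectral projections of $S(A^{(i)})$. These have rank $n_i$ because the indices vanish. The image of $p(\mathsf s)$ also lifts to projections of rank $n_i$. So the two images are equivalent, which proves the claim.

By continuity of $K$-theory, $\alpha_*$ already vanishes with target some separable unital subalgebra $\mathcal B\subset\mathcal M$ containing $\alpha(I)$. By (B) and naturality, $\alpha\otimes e_{11}$ is homotopic to zero. Let $\Phi_t:I\to C([0,1],\mathcal B\otimes\mathbb K)$ be an asymptotic morphism giving the homotopy.

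Fix $\beta>0$. Take the self-adjoint parts of $\Phi_t(x_j-\mathsf s_j)$ for one large $t$. These paths have compact range, so we can compress them to some $M_r(\mathcal B)$ with arbitrarily small error. Add $\mathsf s_j$, sample the paths finely, and lift the samples to sequences of symmetric matrices. This gives $r$ and $m$, *independent of $i$*, such that for all large $i$ there are $\beta$-representations $Y^0,\dots,Y^m$ of $S^k$ on $\mathbb R^{rn_i}$ with
$$Y^0=A^{(i)}\oplus\mathsf s,\qquad Y^m=\mathsf s,\qquad \max_j\|Y^l_j-Y^{l-1}_j\|\le\beta .$$
Here $\mathsf s$ denotes a scalar tuple of the appropriate size.

By Lemmas 3 and 1(b), there are tuples $N^l$ and exact representations $Z^l$ with $Y^l\oplus N^l\approx_{C\sqrt\beta}Z^l$ and $\dim Z^l\le C_\beta rn_i$. Regrouping the summands gives
$$Y^0\oplus\bigoplus_{l=1}^mZ^l\ \approx_{C\sqrt\beta}\ Y^m\oplus\bigoplus_{l=1}^m(Y^{l-1}\oplus N^l)\ \approx_{C\sqrt\beta}\ Y^m\oplus\bigoplus_{l=1}^mZ^l .$$
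The error does not depend on $m$, so it is less than $\gamma$ for small $\beta$. The exact summand added to $A^{(i)}$ has dimension at most $(1+mC_\beta)rn_i$. This contradicts the choice of $A^{(i)}$ for large $i$. ∎

## 5. A stable decomposition with local rank control

Two features of the next result are essential. Its constants do not depend on the number of cells, and rank located at vertices does not contribute to (3).

**Proposition 7.** *Given $D$, $k\le\kappa$ and $\theta>0$, there are $\eta>0$ and $M$ with the following property. Let $K\subset\mathbb R^D$ be a cubical complex of dimension at most $k$. Let $P$ be a projection on a $K$-module $\mathcal K$ with $\lambda_1(P)\le\eta$. Suppose that $PF_\sigma P$ has index zero on $\operatorname{ran}P$ for every $\kappa$-cell $\sigma$.*

*Then there are $K$-modules $\mathcal T,\mathcal E$ and an operator $T:\mathcal E\to\mathcal K\oplus\mathcal T$ of propagation at most $3k$ such that*
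$$\|T^*T-1\|\le\theta,\qquad\|TT^*-P\oplus1\|\le\theta,$$
*and, for every $\Gamma\subset\mathbb R^D$,*
$$\dim\mathcal T(\Gamma)\le M\dim\mathcal K(\Gamma^{+3k}\setminus\mathbb Z^D).\tag{3}$$

*Proof.* We use induction on $k$. If $k=0$, Lemma 4(b) shows that $P$ is within $2\eta$ of its block diagonal. It is therefore within $4\eta$ of a block-diagonal projection. Let $T$ be the inclusion of the range of that projection, and let $\mathcal T=0$.

Let $k\ge1$. Choose $\theta'>0$ with $\theta'+\sqrt{\theta'}<\theta$, and let $\eta',M'$ be the constants for $k-1$ and $\theta'$. Let $\gamma$ be small. Choose $\eta\le\gamma$ so that each $PF_\sigma P$ is a $\delta_\gamma$-representation, using Lemma 4(c). Below, $\sigma$ runs over the $k$-cells. The symbols $o(1)$ and $\simeq$ denote norm errors tending to zero with $\gamma$, uniformly in $K$, $P$ and $\sigma$.

*Step 1: add a summand in each cell.* The tuple $P(F_\sigma-\mathsf s)P$ has range in $\mathcal L_\sigma=P\,\mathcal K(\Omega_\sigma)$. Hence $\mathcal L_\sigma$ reduces $PF_\sigma P$, which equals $\mathsf s$ on the rest of $\operatorname{ran}P$.

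Apply Proposition 6 on $\mathcal L_\sigma$. Since $F_\sigma$ maps $\Omega_\sigma$ onto $S^k$, the added summand has the form $(F_\sigma)_*\mathcal T_\sigma$, where $\mathcal T_\sigma$ is an $\Omega_\sigma$-module with
$$\dim\mathcal T_\sigma\le M_\gamma\dim\mathcal K(\Omega_\sigma).$$
Put $\mathcal T_1=\bigoplus\mathcal T_\sigma$, $\mathcal K_1=\mathcal K\oplus\mathcal T_1$ and $P_1=P\oplus1$. Then $\lambda_1(P_1)\le\eta$. Each $P_1F_\sigma P_1$ is within $\gamma$ of an exact representation $Y^\sigma$ of $S^k$ on $\operatorname{ran}P_1$. Extending functions of $Y^\sigma$ by zero on $\ker P_1$, we have
$$(g\circ F_\sigma)P_1\simeq g(Y^\sigma)\tag{4}$$
uniformly for $g$ in any fixed compact subset of $C(S^k,\mathbb R)$. This holds for the coordinates, hence for polynomials, hence in general.

*Step 2: remove the middle of each cell.* Recall the radial coordinate $t$ on $\Omega_\sigma$. Through $F_\sigma$ it is also a function on $S^k$. Let $\chi_\sigma$ and $\psi_\sigma$ be the indicators of $\{t\le\frac34\}$ and $\{t<\frac14\}$ in $\Omega_\sigma$. Let $E_\sigma\le P_1$ be the spectral projection of $Y^\sigma$ for $\{t\le\frac12\}$.

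Apply (4) to a function equal to $1$ for $t\le\frac12$ and to $0$ for $t\ge\frac34$. This gives $\chi_\sigma E_\sigma\simeq E_\sigma$. Functional calculus on $\chi_\sigma E_\sigma\chi_\sigma$ then gives a projection $Q_\sigma\le\chi_\sigma$ with $Q_\sigma\simeq E_\sigma$. Next apply (4) to a function equal to $1$ for $t\le\frac14$ and to $0$ for $t\ge\frac12$. We obtain
$$Q_\sigma P_1Q_\sigma\simeq Q_\sigma,\qquad \psi_\sigma(P_1-Q_\sigma)\simeq0.\tag{5}$$

Let $|f|\le1$ and $\operatorname{Lip}f\le1$. On $\Omega_\sigma$, the function $f\cdot\min(1,4-4t)$ vanishes on the boundary. So it equals $g\circ F_\sigma$ there for some $g$. By Arzelà–Ascoli, these $g$ lie in a fixed compact set. Hence
$$[f,Q_\sigma]=[g\circ F_\sigma,Q_\sigma]\simeq[g(Y^\sigma),E_\sigma]=0 .$$
The projection $Q=\sum Q_\sigma$ is block diagonal over the cells, so $\lambda_1(Q)=o(1)$.

Put $\psi=\sum\psi_\sigma$. Lemma 4(b), applied to the balls $\Omega_\sigma$, together with (5) gives
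$$QP_1Q\simeq\sum Q_\sigma P_1Q_\sigma\simeq Q,\qquad \psi(P_1-Q)\psi\simeq\sum\psi_\sigma(P_1-Q_\sigma)\psi_\sigma\simeq0 .$$
The errors do not accumulate, because both sums are block diagonal.

The first relation gives $P_1Q\simeq Q$, and so $(P_1-Q)^2\simeq P_1-Q$. The second then gives $(P_1-Q)\psi\simeq0$. Thus there is a projection $P'\le1-\psi$ with
$$P'\simeq P_1-Q,\qquad QP'\simeq0,\qquad\lambda_1(P')=o(1).$$

*Step 3: pass to the skeleton.* Let $K'$ be the $(k-1)$-skeleton. On the complement of the sets $\{t<\frac14\}$, let $\mathrm{pr}$ be the retraction onto $K'$ given by radial projection from the centre of each $k$-cell. It moves points by at most $\sqrt k/2\le1$. Put $\mathcal K'=\mathrm{pr}_*\big((1-\psi)\mathcal K_1\big)$.

If $|f|\le1$ and $\operatorname{Lip}f\le1$ on $K'$, then $f\circ\mathrm{pr}$ extends to the $C$-Lipschitz function $\min(1,4t)\,f\circ\mathrm{pr}$ on $K$. So $\lambda_1(P')=o(1)$ also on $\mathcal K'$. There are no $\kappa$-cells in $K'$. For small $\gamma$, the induction hypothesis therefore gives $T':\mathcal E'\to\mathcal K'\oplus\mathcal T'$.

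Put $\mathcal T=\mathcal T_1\oplus\mathcal T'$ and $\mathcal E=\operatorname{ran}Q\oplus\mathcal E'$, placing $\operatorname{ran}Q_\sigma$ at the centre of $\sigma$. Define $T(\xi,\xi')=\xi+T'\xi'$. Its propagation is at most $3k$. The operator $TT^*=Q+T'T'^*$ is within $\theta'+o(1)$ of $P\oplus1$. Also $\|QT'\|^2\le\theta'+o(1)$, so $\|T^*T-1\|\le\theta'+\sqrt{\theta'}+o(1)$. Fix $\gamma$ so that both errors are at most $\theta$.

Finally, $\dim\mathcal T_1(\Gamma)\le M_\gamma\dim\mathcal K(\Gamma^{+1}\setminus\mathbb Z^D)$. Since $\mathrm{pr}$ fixes the vertices,
$$\dim\mathcal T'(\Gamma)\le M'\dim\mathcal K_1(\Gamma^{+(3k-2)}\setminus\mathbb Z^D)\le M'(1+M_\gamma)\dim\mathcal K(\Gamma^{+3k}\setminus\mathbb Z^D).$$
This proves (3). ∎

## 6. Removing the extra summand

We first split off a commuting summand that accounts, in every region, for a fixed fraction of the rank.

**Lemma 8.** *Suppose $H$ has an $\varepsilon$-dilation. Then $H\approx_{C\varepsilon}Z\oplus H'$, where $Z$ is an $X$-module and $H'$ has a $C\varepsilon$-dilation into an $X$-module $\mathcal K$ satisfying*
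$$\dim\mathcal K(\Gamma)\le3^d\dim Z(\Gamma^{+C\varepsilon})\quad\text{for all }\Gamma.\tag{6}$$

*Proof.* Let $V$ be the dilation, $P=VV^*$ and $\beta=2^{-d-2}$. By Lemma 4(a), choose $a=C\varepsilon$ with $2\lambda_a(P)\le\beta/2$. Tile $\mathbb R^d$ by half-open cubes of side $a$, with indicators $\chi_m$ for $m\in\mathbb Z^d$. Call two cubes adjacent if their closures meet. Nonadjacent cubes are at distance at least $a$.

Let $E_m\le\chi_m$ be the spectral projection of $\chi_mP\chi_m$ for $[\beta,1]$, and put $E=\sum E_m$. Let $N$ be the sum of the projections $\chi_m-E_m$ over one of the $2^d$ parity classes of $m$. By Lemma 4(b), $\|V^*NV\|=\|NPN\|\le2\beta$. Summing over the classes gives $V^*EV\ge\frac12$.

Make $\mathcal K=\operatorname{ran}E$ into a module by placing each nonzero $\operatorname{ran}E_m$ at one point of $X$ in its cube. As an operator into $\mathcal K$, the map $E$ has $\partial E\le a$. By Lemma 1(a), the polar part $V_1$ of $EV$ is a $C\varepsilon$-dilation of $H$ into $\mathcal K$.

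Now go through the cubes with $E_m\ne0$ in order of decreasing rank. Select a cube whenever it is not adjacent to one already selected. Every such cube then equals, or is adjacent to, a selected cube of at least the same rank. Let $E'$ be the sum of the selected $E_m$, and let $Z$ be the submodule $\operatorname{ran}E'$. Then (6) holds.

By Lemma 4(b), $E'PE'\ge(\beta/2)E'$. So the polar part $W$ of $V^*|_Z$ is an isometry with $\partial W\le C\varepsilon$. Lemma 1(b) gives $H'$ and $W'$, and $V_1W'$ is the required dilation. ∎

**Theorem 3′.** *Let $X$ be admissible. There are $\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. If $H$ has an $\varepsilon$-dilation and all $\operatorname{ind}_\tau H$ vanish, then $H$ is within $C\varepsilon$ of an exact representation of $X$.*

By Lemma 3, this implies the first assertion of Theorem 3. The second assertion follows from Lemma 3 and (I1).

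*Proof.* Take $\eta$ and $M$ from Proposition 7, with $k=\kappa$ and $\theta=\frac1{10}$. Fix an integer $L\ge\max(1,2^D3^dM)$, and put $q=16!$. Let $N=\lfloor c_0/\varepsilon\rfloor$, where the constant $c_0<1$ is chosen in Step 2. We take $\varepsilon_0\le c_0$, so that $c_0/2\le N\varepsilon\le c_0$.

Apply Lemma 8. Let $V$ be the dilation of $H'$ into $\mathcal K$, and put $P=VV^*$. By (I1), the indices of $H'$ vanish.

The dilate $NK$ is again a cubical complex. Use $N\varphi$ to regard $X$-modules as $NK$-modules. In these coordinates,
$$\lambda_1(P)\le C\sqrt{c_0},\qquad\dim\mathcal K(\Gamma)\le3^d\dim Z(\Gamma^{+C}),\tag{7}$$
where $C$ does not depend on $c_0$.

*Step 1: move most of the rank to a lattice.* For $v\in\mathbb Z^D$, the open cube $U_v=\{|x-v|_\infty<1\}$ contains the $L$ disjoint shells
$$\Big\{\tfrac12+\tfrac{l-1}{2L}<|x-v|_\infty<\tfrac12+\tfrac l{2L}\Big\},\qquad l=1,\dots,L .$$
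Choose one of them, $\Sigma_v$, with
$$\dim\mathcal K(\Sigma_v)\le L^{-1}\dim\mathcal K(U_v).\tag{8}$$
Let $u_v$ equal $1$ on the closed cube enclosed by $\Sigma_v$ and $0$ beyond $\Sigma_v$, and let it be linear in $|x-v|_\infty$ across $\Sigma_v$. Then $\sum u_v\ge1$. Put
$$g(x)=\frac{\sum_v u_v(x)\,v}{\sum_v u_v(x)} .$$
This map is $CL$-Lipschitz.

Let $x\in NK$. The $v$ with $x\in U_v$ are the vertices of the smallest cell containing $x$, and there are at most $16$ of them. So the segment $[x,g(x)]$ lies in $NK$ and has length at most $2$. If $x$ lies in no $\Sigma_v$, then $g(x)$ is the mean of at most $16$ lattice points, and hence $qg(x)\in\mathbb Z^D$.

*Step 2: decompose stably.* We apply Proposition 7 to $P$ on the module $(qg)_*\mathcal K$ over $qNK$. On this module $\lambda_1(P)\le CqL\sqrt{c_0}$, which is at most $\eta$ for small $c_0$.

To check the indices, let $\sigma$ be a $\kappa$-cell of $qNK$. It lies in $qN\tau$ for some $\kappa$-cell $\tau$ of $K$. Deform $g$ linearly to the identity, and then deform the ball $\Omega_\sigma$ to $qN\Omega_\tau$. This joins $F_\sigma\circ qg\circ N\varphi$ to $F_\tau\circ\varphi$ through $CqLN$-Lipschitz maps on $X$. By (I2), for small $c_0$ the required index equals $\operatorname{ind}_\tau H'=0$.

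Fix such a $c_0$. Proposition 7 gives $\mathcal T$, $\mathcal E$ and $T$. Divide positions by $q$, so that $\mathcal T$ and $\mathcal E$ become $NK$-modules.

*Step 3: find $\mathcal T$ inside $Z$.* In the sums below, $v$ ranges over the lattice points for which $U_v$ meets $\Gamma^{+3}$. Each point lies in at most $2^D$ of the cubes $U_v$. By (3), (8) and (7),
$$\dim\mathcal T(\Gamma)\le M\sum_v\dim\mathcal K(\Sigma_v)\le\frac ML\sum_v\dim\mathcal K(U_v)\le\frac{2^DM}L\dim\mathcal K(\Gamma^{+C})\le\dim Z(\Gamma^{+C'}).$$
By Hall's marriage theorem, the joint eigenvalues of $\mathcal T$, counted with multiplicity, can be matched injectively to joint eigenvalues of $Z$ at distance at most $C'$. Return to $X$, where distances are smaller by a factor comparable to $N$. We obtain
$$Z\approx_{C\varepsilon}Z'\oplus\mathcal T$$
for some $X$-module $Z'$.

*Step 4: conclude.* With the original positions in $X$, the operator $T:\mathcal E\to\mathcal K\oplus\mathcal T$ has propagation at most $C\varepsilon$. By (2), $\partial T\le C\varepsilon$.

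The two norm estimates of Proposition 7 give $\dim\mathcal E=\operatorname{rank}(P\oplus1)$. So $B=(V\oplus1)^*T$ is a square matrix, with $\|BB^*-1\|\le\frac1{10}$ and $\partial B\le C\varepsilon$. Its polar part is unitary, and Lemma 1(a) gives $H'\oplus\mathcal T\approx_{C\varepsilon}\mathcal E$. Therefore
$$H\approx_{C\varepsilon}Z'\oplus\mathcal T\oplus H'\approx_{C\varepsilon}Z'\oplus\mathcal E,$$
and the last tuple is an exact representation of $X$. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 2

Let $\delta=\max\|[H_i,H_j]\|$, which we may assume positive. For large $t$, the matrices $\frac12+H_j/t$ have spectrum in $[0,1]$. They therefore form a $(\delta/t^2)$-model of $[0,1]^d$. The cube is contractible, so for large $t$ all indices vanish by (I1). Apply Theorem 3 and undo the rescaling. Optimality is shown below. ∎

### Proof of Theorem 1

The sphere is bi-Lipschitz equivalent to the boundary of a cube, and the torus to a product of two boundaries of squares. Over $\mathbb R$ there are no $\kappa$-cells, so Theorem 3 applies at once.

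Let $\mathbb F\ne\mathbb R$. Then $\nu=\operatorname{ind}(H,f)$ for a fixed map $f:X\to S^2$ of degree one. For the sphere, $f$ is the identity. For the suitably oriented torus, this is the usual definition of the Bott and Pfaffian–Bott indices, and over $\mathbb C$ it equals the winding number [EL].

Orient the cells so that each $F_\tau\circ\varphi$ has degree one. By Hopf's theorem these maps are homotopic to $f$. So (I1) gives $\operatorname{ind}_\tau H=\nu$ for every $\tau$. Theorem 3 now settles the case $\nu=0$.

Let $\nu\ne0$, and put $r=n^{-1/2}$. By Lemma 3, $H$ has an $\varepsilon$-dilation $V$ with $\varepsilon=C\sqrt\delta$. Put $P=VV^*$. By choosing first $c$ and then $\delta_0$, we can make both $\varepsilon/r$ and $r$ as small as needed, while keeping $r\le C\sqrt\delta$.

The tuple $G=G_n^+\oplus G_n^-$ is a $(C/n)$-model of index zero. Hence $G\approx_{Cr}Y$ for an exact representation $Y$. We will show that $H$ approximately contains $|\nu|$ copies of $Y$.

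*Step 1: each ball of radius $r$ centred in $X$ contains at most $M_0$ joint eigenvalues of $Y$, for an absolute integer $M_0$.* The eigenvalues in the ball about $y$ give a subspace $\mathcal L$ on which
$$\sum_j\|(G_j-y_j)\xi\|^2\le C\|\xi\|^2/n .$$
As a complex tuple, $G$ has at most four blocks, each of size $n$.

For the sphere, $\sum(G_j-y_j)^2=2-2\,y\cdot G$. On each block this operator has simple nonnegative eigenvalues, spaced at least $4/n$ apart. The min–max principle bounds $\dim\mathcal L$.

For the torus, let $\Pi_1,\Pi_2$ be the spectral projections of the two unitaries of $G$ for arcs of length $C'r$ about the two components of $y$. For large $C'$ we have $\|(1-\Pi_l)\xi\|\le\|\xi\|/4$ on $\mathcal L$, and so $\|\Pi_1\Pi_2\xi\|\ge\|\xi\|/2$ there. In each block, vectors from the two eigenbases have inner products of modulus $n^{-1/2}$. Hence
$$\tfrac14\dim\mathcal L\le\|\Pi_1\Pi_2\|_{\mathrm{HS}}^2\le C(rn)^2/n=C .$$

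*Step 2: embed $Y^{\oplus|\nu|}$.* List the joint eigenvalues $y_i$ of $Y$ with multiplicity. Choose an integer $N$ comparable to $1/r$ such that the squares of $NK$ have diameter at most $r$ in $X$. Assign each $y_i$ to a square containing it. By Step 1, each square receives at most $M_0$ points. So in $M_0NK$ we can give each $y_i$ its own square $\sigma_i$ inside the assigned one.

Let $\chi_i$ be the indicator of the subset of $X$ corresponding to $\Omega_{\sigma_i}$. This set lies within $r$ of $y_i$. The sets are at mutual distance at least $c'r$, with $c'$ absolute.

Put $f^i=F_{\sigma_i}\circ M_0N\varphi$. Deforming balls and applying (I2) gives $\operatorname{ind}(V^*f^iV)=\nu$, since $\varepsilon/r$ is small. The last coordinate of $f^i$ is at most $2\chi_i-1$. By Lemma 5, $V^*\chi_iV$ has at least $|\nu|$ eigenvalues that are at least $\frac12$. The same is then true of $\chi_iP\chi_i$.

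Choose a projection $E_i\le\chi_i$ of rank $|\nu|$ with $E_iPE_i\ge E_i/2$, and put $E=\sum E_i$. Since $\varepsilon/r$ is small, Lemma 4 gives $EPE\ge E/4$.

Place $\operatorname{ran}E_i$ at $y_i$. This identifies $\operatorname{ran}E$ with $Y^{\oplus|\nu|}$, and $\partial(V^*|_{\operatorname{ran}E})\le\varepsilon+r$. By Lemma 1, $H\approx_{Cr}Y^{\oplus|\nu|}\oplus H'$, where $H'$ has a $Cr$-dilation.

*Step 3: round the remainder.* We now have
$$H\approx_{Cr}\big(G_n^{\operatorname{sign}\nu}\big)^{\oplus|\nu|}\oplus H'',\qquad H''=\big(G_n^{-\operatorname{sign}\nu}\big)^{\oplus|\nu|}\oplus H' .$$
The tuple $H''$ has a $Cr$-dilation, and its index is zero by (I1). Apply Theorem 3′ to $H''$. ∎

### Optimality

Let $\sigma_1,\sigma_3$ now denote the real Pauli matrices. If $(t\sigma_1,t\sigma_3)$ is within $s$ of a commuting pair, then $2t^2\le4ts+2s^2$, so $s\ge t/3$.

Apply this to the triple $(t\sigma_1,t\sigma_3,\sqrt{1-2t^2})$ and to the symmetric unitaries $\sqrt{1-t^2}+it\sigma_1$ and $\sqrt{1-t^2}+it\sigma_3$. These examples make sense over each $\mathbb F$. They have $\delta=2t^2$, and their index is zero, as one sees by letting $t\to0$. So the exponent $1/2$ cannot be improved in Theorem 1 or Theorem 2.

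The value of $\kappa$ is also optimal. On the cube of dimension $\kappa+1$ every map to a sphere is null-homotopic, yet even qualitative approximation fails. The counterexamples are the spin triples over $\mathbb C$ and their doubles over $\mathbb H$ [HL], and five real symmetric matrices [BLR, CL].

## 8. Wannier functions

Let $X$ be admissible. Consider finitely many sites on the dilate $LX$, each with any finite number of orbitals. Let $h$ be a self-adjoint Hamiltonian over $\mathbb F$ with propagation at most $R$, norm at most $J$, and no spectrum in $(-\Delta/2,\Delta/2)$. Let $P$ be its negative spectral projection, and put $\ell=RJ/\Delta$.

**Theorem 4.** *Suppose that $L\ge C\ell$ and that the indices of the tuple $(Px_jP/L)_j$ on $\operatorname{ran}P$ vanish. Then $\operatorname{ran}P$ has an orthonormal basis $(w_a)$ over $\mathbb F$, with centres $y_a\in LX$, such that for all $j$ and all scalars $c_a$,*
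$$\Big\|\sum_a(x_j-y_{a,j})w_ac_a\Big\|\le C\ell\Big(\sum_a|c_a|^2\Big)^{1/2},\qquad\big\|e^{|x-y_a|/(C\ell)}w_a\big\|\le C .$$

For $X=S^2$, the first bound is localization to length $O(v_{LR}/\Delta E)$ in the sense of [HL]. The second is exponential localization, measured in $\ell^2$. These are the two properties asked about in [HL, §5.2]. Taking $X$ to be a cube, no index hypothesis is needed for real Hamiltonians on finite subsets of $\mathbb R^d$ with $d\le4$.

For complex Hamiltonians on the infinite lattice $\mathbb Z^2$ with zero Chern number, exponential localization is due to Bols [B]. He also obtains it by upgrading a less well localized basis.

*Proof.* Fix $j$, and write $B_u=e^{ux_j}Be^{-ux_j}$. We begin with the Combes–Thomas argument. Since $\Delta\le2J$, we have $R\le2\ell$. For $|u|\ell\le\frac18$, (2) gives $\|h_u-h\|\le2|u|RJ\le\Delta/4$. We also have
$$P_u-P=-\frac1{2\pi}\int_{\mathbb R}\big((h_u-it)^{-1}-(h-it)^{-1}\big)\,dt .$$
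The resolvent identity gives $\|P_u-P\|\le2\|h_u-h\|/\Delta\le4|u|\ell$. In particular $\partial P\le4\ell$.

The inclusion of $\operatorname{ran}P$ is thus a $(4\ell/L)$-dilation of $(Px_jP/L)_j$. Theorem 3′ gives an $LX$-module $\mathcal E$ and an isometry $W$ from $\mathcal E$ onto $\operatorname{ran}P$. As a map into the space of all sites, it satisfies $\partial W\le C\ell$.

Fix a smooth real function $\omega$ supported in the unit ball, with $\omega(0)=1$. Multiply the $(x,y)$ block of $W$ by $\omega((x-y)/r)$. The result $T$ has propagation at most $r$. Writing $\omega$ as a Fourier integral shows that $\|T-W\|\le C\,\partial W/r$. Choose $r=C\ell$ so that this is at most $\frac1{20}$.

Put $B=PT$. Then $\|B-W\|\le\frac1{20}$ and $\partial B\le C\ell$. The polar part $W'$ of $B$ is an isometry into $\operatorname{ran}P$, and it is onto by dimension. Lemma 1(a) gives $\partial W'\le C\ell$.

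For $|u|\ell\le c$, (2) and the bound on $P_u$ give $\|B_{\pm u}-W\|\le\frac1{10}$. Hence $(B^*B)_u=(B_{-u})^*B_u$ is within $\frac14$ of $1$. The binomial series for $(B^*B)^{-1/2}$ now gives $\|W'_u\|\le2$.

Let $(e_a)$ be an orthonormal joint eigenbasis of $\mathcal E$, with eigenvalues $y_a$, and put $w_a=W'e_a$. The first estimate of the theorem is $\partial W'\le C\ell$. The second follows by combining the bounds $\|e^{\pm c(x_j-y_{a,j})/\ell}w_a\|\le2$ over both signs and all $j$. ∎
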